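\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage[margin=2.2cm]{geometry}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Imr}{Im}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prob}{Problem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{ex}{Example}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\title[Incompressible flows of least action]{Uniqueness of incompressible flows of least action on the interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

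\begin{document}

\begin{abstract}
This paper concerns Brenier's relaxed least action principle for incompressible fluids. We prove that on an interval, every joint law of the initial and final positions has exactly one minimizer. This was known when the pressure is smooth. The proof turns the velocity distributions of a minimizer into a holomorphic function on a twistor space, and continues this function from the boundary of the interval. It follows that every permuton is joined to the identity by a unique path of least energy.

In every dimension, we show that the pressure gradient has no singular part and that almost every particle obeys Newton's law. We also construct minimizers whose pressure is not semiconcave, contrary to a conjecture of Brenier.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}
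Let $D=[0,1]^d$. The action of a continuous path $\gamma:[0,1]\to\R^d$ is
\[A(\gamma)=\frac12\int_0^1|\dot\gamma|^2\,dt,\]
with $A(\gamma)=\infty$ unless $\gamma\in H^1$. An \emph{incompressible flow} is a probability measure $\eta$ on the continuous paths in $D$ under which $\gamma(t)$ is uniformly distributed for every $t$. Write $\E$ for integration against $\eta$, and put $A(\eta)=\E A(\gamma)$. A \emph{coupling} is a probability measure on $D\times D$ with uniform marginals. For instance, a measure-preserving map $T:D\to D$ defines the coupling carried by its graph. A \emph{minimizer} for a coupling $\nu$ is a flow of least action among the incompressible flows for which $(\gamma(0),\gamma(1))$ has law $\nu$. Brenier \cite{B89} proved that every coupling has a minimizer, whose action is bounded by a constant depending only on $d$; see also \cite{AF09}. Our subject is the following question.

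\begin{prob}[Uniqueness in dimension one]\label{prob:unique}
Let $d=1$, and let $\nu$ be a coupling. Determine whether $\nu$ has only one minimizer.
\end{prob}

\begin{ex}
Both the boundary and the dimension matter. On the circle $\R/\Z$, the map $x\mapsto x+\frac12$ is reached by the two rigid motions with velocities $\pm\frac12$. Both are minimizers, because each particle follows a shortest path. On the disk, the map $x\mapsto-x$ is reached by two rigid rotations and by many other minimizers; see Brenier \cite{B89} and Bernot--Figalli--Santambrogio \cite{BFS}.
\end{ex}

The model comes from Arnold's description \cite{A} of the Euler equations as the geodesic equation on the volume-preserving diffeomorphisms. Shnirelman \cite{Sh} showed that shortest paths in this group need not exist, and Brenier restored existence by allowing trajectories to split and cross. A minimizer still has a pressure. Namely, by Brenier \cite{B93}, there is a distribution $p$ such that
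\begin{equation}\label{eq:pressure}
\E\int_0^1\dot\gamma\cdot\frac d{dt}w(t,\gamma(t))\,dt=\langle\nabla p,w\rangle\quad\text{for }w\in C_0^\infty\left((0,1)\times(0,1)^d;\R^d\right),
\end{equation}
and $\nabla p$ is the same for all minimizers for $\nu$.

The closest earlier result is due to Bernot--Figalli--Santambrogio \cite{BFS}, who answered Problem \ref{prob:unique} positively when the pressure is smooth. The known regularity of the pressure is far weaker. Brenier \cite{B99} proved that $\nabla p$ is locally a measure. Ambrosio--Figalli \cite{AF08} improved this to $p\in L^2_\loc((0,1);BV_\loc)$. They also showed that on the torus, almost every trajectory locally minimizes the action with potential $p$ \cite{AF09}. Smoothness is in fact false: Brenier \cite{B13} gave an example in which $p$ is semiconcave in $x$ but not smooth. As far as we know, Problem \ref{prob:unique} has remained open for general couplings.

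Our first main theorem settles it.

\begin{thm}[Uniqueness on the interval]\label{thm:unique}
Let $d=1$. Every coupling has exactly one minimizer $\eta$. Moreover, there is a set of paths of full $\eta$-measure on which $\gamma\mapsto(\gamma(t),\dot\gamma(t))$ is defined and injective for every $t\in(0,1)$.
\end{thm}

The main idea is taken from Han \cite{H}. He studied measures on the unit tangent bundle of a surface which are invariant under the geodesic flow and project to the area. He observed that, after symmetrization, the uniform projection makes the Carath\'eodory transforms of the conditional measures into one holomorphic function on the transport twistor space of Bohr--Paternain \cite{BP}. Positivity controls this function however singular the measure is. Incompressibility is also a condition of uniform projection, and for $d=1$ space-time is a surface. The corresponding transform is the Cauchy transform in the velocity. For smooth solutions of kinetic equations, it is a classical tool in the theory of Benney's equations; see Gibbons \cite{G}.

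\begin{rmk}[Outline of the proof]
Let $\mu_{t,x}$ be the distribution of the velocities at $(t,x)$, and let $G(t,x,z)$ be its Cauchy transform. Newton's law and incompressibility give
\[\left(\partial_t+z\partial_x-(\partial_xp)\partial_z\right)G=0\quad\text{for }\Imr z>0.\]
This Cauchy--Riemann equation persists when we add fluid at rest outside the interval. So two minimizers give two holomorphic functions which agree outside the interval. The complex structure is too rough for the identity theorem. However, on a level curve of the first function, the second one satisfies an equation from which the pressure has disappeared, and we prove unique continuation for that equation. Thus, both minimizers have the same $\mu_{t,x}$. A separate variational argument shows that distinct trajectories are never tangent, so that $\mu_{t,x}$ determines the flow.
\end{rmk}

This argument starts from Newton's law, which has no direct meaning when $\nabla p$ is only a measure. Our second main theorem supplies it in every dimension, and improves the $BV$ regularity of \cite{AF08} to Sobolev regularity.

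\begin{thm}[Newton's law]\label{thm:newton}
Let $d\ge1$, and let $\eta$ be a minimizer. Then the pressure can be chosen in $L^2_\loc((0,1);W^{1,1}(D))$. Moreover, $\eta$-almost every path belongs to $W^{2,1}_\loc(0,1)$ and satisfies
\[\ddot\gamma(t)=-\nabla p(t,\gamma(t))\quad\text{for almost every }t.\]
\end{thm}

Brenier \cite{B13} conjectured that the pressure is always locally semiconcave in $x$. Our third main theorem disproves this. For $d=1$, intervals $K,I\subset(0,1)$, and $h>0$, write
\[N_p(K,I,h)=\int_K\int_{\{x:x\pm h\in I\}}\big(p(t,x+h)+p(t,x-h)-2p(t,x)\big)_+\,dxdt.\]

\begin{thm}[Failure of semiconcavity]\label{thm:rough}
There is an invertible measure-preserving map $T$ of $[0,1]$ whose pressure satisfies
\[\limsup_{h\to0^+}h^{-s}N_p(K,I,h)=\infty\]
for every $s>\frac32$, every non-empty open interval $K$, and every open interval $I$ containing $\frac12$. There is also a coupling whose pressure has this property and does not depend on $t$.
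\end{thm}

In particular, near $x=\frac12$, the pressure is not semiconcave with a constant locally integrable in $t$, and $\partial_x^2p$ is not a measure. Indeed, either property would give $N_p=O(h^2)$. The example extends to every dimension: for $T\times\mathrm{id}$, it is optimal to leave the other coordinates at rest, and the pressure is $p(t,x_1)$. Our map $T$ is discontinuous, and we do not address smooth final configurations. We also leave open whether the pressure always has $s$ derivatives in $L^1$ for some $1<s\le\frac32$.

\subsection{Shortest paths of permutons}
For $d=1$, couplings are the limits of large permutations, and are called permutons. Equip them with the quadratic Wasserstein distance on the square. The energy of a path $(\nu_t)_{0\le t\le1}$ of permutons is the integral of its squared metric speed. Motivated by random sorting networks, Rahman--Vir\'ag--Vizer \cite{RVV} proved that there is a unique path of least energy from the identity to the reverse permuton. Theorem \ref{thm:unique} extends this to every target.

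We use the \emph{superposition principle} \cite[Theorem 8.2.1]{AGS}. Suppose that a weakly continuous family of probability measures $\rho_t$ on $\R^d$ solves $\partial_t\rho+\Div(u\rho)=0$, with $\int_0^1\int|u|^2\,d\rho_tdt<\infty$. Then there is a random path with one-time marginals $\rho_t$ and mean action $\frac12\int_0^1\int|u|^2\,d\rho_tdt$. Every Wasserstein path of finite energy solves such an equation, with $\int_0^1\int|u|^2\,d\rho_tdt$ equal to its energy \cite[Theorem 8.3.1]{AGS}.

\begin{thm}[Shortest paths of permutons]
Every permuton $\nu$ is joined to the identity by exactly one path of permutons of least energy. At time $t$, it is the law of $(\gamma(\frac{1-t}2),\gamma(\frac{1+t}2))$ under the minimizer for $\nu$.
\end{thm}

\begin{proof}
The stated path has energy at most the least action for $\nu$. Conversely, represent a path of finite energy from the identity to $\nu$ by a random path $(X,Y)$ as above. Then $X(0)=Y(0)$. Run $X$ backwards and then $Y$ forwards, both at double speed. This is an incompressible flow with endpoint law $\nu$, and its action equals the energy of the path. If this energy is minimal, then the flow is the minimizer of Theorem \ref{thm:unique}.
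\end{proof}

\subsection*{Organization of the paper}
Theorem \ref{thm:newton} is proved in Section \ref{sec:traj}, and Theorem \ref{thm:unique} in Section \ref{sec:interval}. Appendix \ref{sec:rough} contains the construction for Theorem \ref{thm:rough}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Trajectories}\label{sec:traj}
This section is devoted to Theorem \ref{thm:newton}. Fix $d\ge1$ and a minimizer $\eta$. Let $R:\R^d\to D$ be the folding map, which replaces each coordinate by its distance to $2\Z$. Folding does not increase the action. We extend functions from $D$ to $\R^d$ by composition with $R$. Call a random vector $Y$ symmetric if its law is invariant under the sign change of each coordinate. Then
\begin{equation}\label{eq:fold}
R(X+Y)\text{ is uniform on }D\text{ if }X\text{ is uniform on }D\text{ and }Y\text{ is symmetric and independent of }X.
\end{equation}
Indeed, giving random signs to the coordinates of $X$ does not change the law of $R(X+Y)$, and it makes $X$ uniform modulo $2\Z^d$.

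\subsection{The acceleration}
We compare $\eta$ with its translates in space and time, as Brenier did in \cite{B99}. The additional step is to mollify the resulting velocity field along each trajectory.

\begin{lemma}[Weighted bound on the acceleration]\label{lemma:acc}
The quantity $\E|\dot\gamma(t)|^2$ is constant almost everywhere in $t$. Almost every path belongs to $W^{2,1}_\loc(0,1)$, and for every compact interval $K\subset(0,1)$,
\begin{equation}\label{eq:acc}
\E\int_K\frac{|\ddot\gamma|^2}{1+|\dot\gamma|^2}\,dt<\infty.
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1: Translates.} Let $\chi\in C_0^\infty(0,1)$. For small $\ve>0$ and $(\tau,y)\in Q_\ve=[-\ve,\ve]^{1+d}$, put
\[\omega_{\tau,y}(t)=\gamma(t+\tau\chi(t))+y\chi(t).\]
This path has the same endpoints as $\gamma$. A change of variables gives
\[A(\omega_{\tau,0})=\frac12\int_0^1|\dot\gamma(s)|^2\left(1+\tau\dot\chi(s)+O(\tau^2)\right)ds.\]
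The paths $\omega_{\tau,0}$ form a competitor for $\eta$, so the term linear in $\tau$ has mean zero. As $\chi$ is arbitrary, $\E|\dot\gamma(t)|^2$ is constant.

Now take $\chi=1$ near $K$, and let $(\tau,y)$ be uniform on $Q_\ve$ and independent of $\gamma$. Write $\langle\cdot\rangle$ for the average over $Q_\ve$, and $\omega=\omega_{\tau,y}$. The terms linear in $\tau$ or in $y$ average to zero, so
\[\E\langle A(\omega)\rangle\le A(\eta)+C\ve^2.\]

\textit{Step 2: The variance of the velocity.} Let $u_\gamma(t,x)$ be a Borel version of the conditional mean of $\dot\omega(t)$ given $\gamma$, $t$, and $\omega(t)=x$. For almost every $\gamma$, the laws of $\omega(t)$ given $\gamma$ solve the continuity equation with velocity $u_\gamma$. By the superposition principle, there is a measure $\xi_\gamma$ on paths with these marginals and with mean action
\[\frac12\left\langle\int_0^1|u_\gamma(t,\omega)|^2\,dt\right\rangle=\langle A(\omega)\rangle-\frac12\left\langle\int_0^1|\dot\omega-u_\gamma(t,\omega)|^2\,dt\right\rangle.\]
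These conditions on $(\gamma,\xi_\gamma)$ are Borel, so $\xi_\gamma$ can be chosen $\eta$-measurably by the Jankov--von Neumann selection theorem. The paths of $\xi_\gamma$ join $\gamma(0)$ to $\gamma(1)$. By \eqref{eq:fold}, the image of $\E\xi_\gamma$ under folding is a competitor for $\eta$. Minimality therefore gives
\[\E\left\langle\int_0^1|\dot\omega-u_\gamma(t,\omega)|^2\,dt\right\rangle\le C\ve^2.\]
Keep only the times $t=s-\tau$ with $s\in K$. We find that
\[g_\ve(\gamma,s)=\frac1\ve\left\langle|u_\gamma(s-\tau,\gamma(s)+y)-\dot\gamma(s)|^2\right\rangle^{1/2}\]
is bounded in $L^2(\eta\otimes ds|_K)$ as $\ve\to0$.

\textit{Step 3: Mollification.} Let $\tilde u_\gamma$ be the convolution of $u_\gamma$ in $(t,x)$ with a standard mollifier supported in $Q_{\ve/2}$. For almost every $\gamma$, the function $g_\ve(\gamma,\cdot)$ is finite almost everywhere. So $\tilde u_\gamma$ is defined and smooth near the graph of $\gamma|_K$. Subtracting the constant $\dot\gamma(s)$ inside the convolution gives
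\[|\tilde u_\gamma(s,\gamma(s))-\dot\gamma(s)|\le C\ve g_\ve\quad\text{and}\quad|\nabla_{t,x}\tilde u_\gamma(s,\gamma(s))|\le Cg_\ve.\]
Hence, $v_\ve(s)=\tilde u_\gamma(s,\gamma(s))$ is absolutely continuous, converges to $\dot\gamma$ in $L^2(\eta\otimes ds|_K)$, and satisfies
\[|\dot v_\ve|\le Cg_\ve(1+|\dot\gamma|).\]
Along a subsequence, $\dot v_\ve/(1+|\dot\gamma|)$ converges weakly in $L^2$ to some $b$. Since $1+|\dot\gamma|\in L^2$, we may pass to the limit in
\[\E\,\one_B\int_Kv_\ve\dot\phi\,ds=-\E\,\one_B\int_K\dot v_\ve\phi\,ds\]
for every Borel set $B$ of paths and every test function $\phi$ supported in $K$. So $\ddot\gamma=b(1+|\dot\gamma|)$ on $K$ for almost every $\gamma$, which gives \eqref{eq:acc}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:newton}}
Integrate by parts in \eqref{eq:pressure}. This gives
\begin{equation}\label{eq:mean}
-\nabla p(t,x)=\E\left[\ddot\gamma(t)\mid\gamma(t)=x\right].
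\end{equation}
By Lemma \ref{lemma:acc} and the Cauchy--Schwarz inequality, $t\mapsto\E|\ddot\gamma(t)|$ belongs to $L^2_\loc(0,1)$. So we may choose $p\in L^2_\loc((0,1);W^{1,1}(D))$.

It remains to remove the conditional expectation from \eqref{eq:mean}. For $\psi\in H^1$ with compact support in $(0,1)$, define the excess
\[\Ec(\gamma,\psi)=\int_0^1\left(\dot\gamma\cdot\dot\psi+\frac12|\dot\psi|^2-p(t,\gamma+\psi)+p(t,\gamma)\right)dt.\]
The next lemma is a form of the Lagrange multiplier inequality of \cite{B93, AF09}. We include a proof for the cube.

\begin{lemma}[Non-negative excess]\label{lemma:excess}
Let $\psi\in C_0^\infty((0,1);\R^d)$. Then $\Ec(\gamma,\psi)\ge0$ for almost every $\gamma$.
\end{lemma}

\begin{proof}
Fix a Borel set $B$ of paths, and $\chi\in C_0^\infty(0,1)$ with $\chi=1$ near $\supp\psi$. Let $Y$ be symmetric and independent of $\gamma$, with a smooth density supported in the ball of radius $\delta$. Let $\xi$ be the law of
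\[R\circ\left(\gamma+\one_B(\gamma)\psi+Y\chi\right),\]
and write $1+\sigma(t,\cdot)$ for its density at time $t$. By \eqref{eq:fold}, $\sigma=0$ for $t\notin\supp\psi$. Because of the convolution with the law of $Y$, the extension of $\sigma$ to the torus $\R^d/2\Z^d$ is of class $H^1$ in $t$ with values in $C^k$, for every $k$.

Put $w=\nabla\Delta^{-1}\sigma$ on this torus. By symmetry, $w$ is tangent to the faces of $D$. We correct the density by Moser's method \cite{M}. For fixed $t$, the flow of $-w/(1+s\sigma)$ from $s=0$ to $s=\theta$ carries $dx$ to $(1+\theta\sigma)\,dx$. Its inverse $\Psi_\theta(t,\cdot)$ preserves $D$, and
\[\Psi_\theta=\mathrm{id}+\theta w+O(\theta^2)\quad\text{in }H^1((0,1);C^1(D)).\]
For small $\theta>0$, applying $\Psi_\theta$ to the paths of $(1-\theta)\eta+\theta\xi$ gives a competitor for $\eta$. The derivative of its action at $\theta=0$ is non-negative, that is,
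\[A(\xi)-A(\eta)+\E\int_0^1\dot\gamma\cdot\frac d{dt}w(t,\gamma)\,dt\ge0.\]
By \eqref{eq:mean}, the last term equals $\iint\nabla p\cdot w=-\iint p\sigma$. Let $\delta\to0$. Since translations are continuous in $L^1$, we obtain $\E[\one_B\Ec(\gamma,\psi)]\ge0$. This holds for every $B$, and the lemma follows.
\end{proof}

As $h\to0$, the quotient $(p(t,x+h\psi(t))-p(t,x))/h$ converges to $\psi\cdot\nabla p$ in $L^1(dtdx)$. Apply Lemma \ref{lemma:excess} to $h\psi$ with both signs of $h$. Since $\gamma(t)$ is uniformly distributed, we conclude that
\[\int_0^1\left(\dot\gamma\cdot\dot\psi-\nabla p(t,\gamma)\cdot\psi\right)dt=0\]
for almost every $\gamma$. Letting $\psi$ run over a countable dense set proves Theorem \ref{thm:newton}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The interval}\label{sec:interval}
We now prove Theorem \ref{thm:unique}, so let $d=1$. For a minimizer $\eta$, let $\mu_{t,x}$ be the conditional law of $\dot\gamma(t)$ given $\gamma(t)=x$. Write
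\[m(t,x)=\int_\R v^2\,d\mu_{t,x}(v).\]
For $\phi\in C_0^1((0,1)\times[0,1])$, the identity $\E\int\frac d{dt}\phi(t,\gamma)\,dt=0$ reads $\iint\partial_x\phi\int v\,d\mu_{t,x}\,dxdt=0$. So $\mu_{t,x}$ has mean zero. By \eqref{eq:pressure}, we may then take
\begin{equation}\label{eq:pm}
p=-m.
\end{equation}
By Theorem \ref{thm:newton}, this function has a representative in $L^2_\loc((0,1);C([0,1]))$, which we use from now on. Write $F=-\partial_xp$ for the force.

\subsection{The Cauchy transform and the twistor space}
Surround the interval by fluid at rest. That is, put
\[\mu_{t,x}=\delta_0\quad\text{and}\quad F(t,x)=0\quad\text{for }x\notin[0,1].\]
Denote by $\Hb$ the upper half-plane. Our twistor space is $(0,1)\times\R\times\Hb$, with the Cauchy--Riemann operators $\partial_{\bar z}$ and $\partial_t+z\partial_x+F\partial_z$. On this space, consider
\[G(t,x,z)=\int_\R\frac{d\mu_{t,x}(v)}{v-z}.\]
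Since $\mu_{t,x}$ is a probability measure, $|G|\le1/\Imr z$. Outside the interval, $G=-1/z$. For a disk $O$ with closure in $\Hb$, write $\Bc(O)$ for the Hilbert space of square-integrable holomorphic functions on $O$. The following lemma is the counterpart of Han's construction \cite[Section 2.3]{H}.

\begin{lemma}[Holomorphicity of the Cauchy transform]\label{lemma:CR}
The map $(t,x)\mapsto G(t,x,\cdot)$ belongs to $H^1_\loc((0,1)\times\R;\Bc(O))$. For almost every $(t,x)$ and every $z\in O$,
\begin{equation}\label{eq:CR}
\partial_tG+z\partial_xG+F\partial_zG=0.
\end{equation}
\end{lemma}

\begin{proof}
Fix $z\in O$ and $\phi\in C_0^\infty((0,1)\times\R)$. By Theorem \ref{thm:newton} and the identity $v/(v-z)=1+z/(v-z)$,
\[0=\E\int_0^1\frac d{dt}\frac{\phi(t,\gamma)}{\dot\gamma-z}\,dt=\int_0^1\int_0^1\big(G\partial_t\phi+(1+zG)\partial_x\phi-\phi F\partial_zG\big)\,dxdt.\]
For $x\notin[0,1]$, the integrand is $-\partial_t\phi/z$, whose integral in $t$ vanishes. So we may integrate over all $x\in\R$. The constant $1$ is the density of the fluid, and it drops out because $\int_\R\partial_x\phi\,dx=0$. This is the only place in the computation where the density needs to be constant. We obtain \eqref{eq:CR} in the sense of distributions.

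Uniformly in $z\in O$,
\[|F\partial_zG|^2\le CF^2\left(\int\frac{d\mu_{t,x}(v)}{1+v^2}\right)^2\le CF^2\int\frac{d\mu_{t,x}(v)}{1+v^2}.\]
By Newton's law and \eqref{eq:acc}, the right-hand side is integrable on $K\times\R$ for compact $K\subset(0,1)$. Let $\chi\in C_0^\infty(0,1)$. Then $g=\chi(t)(G+1/z)$ has compact support, and $g$ and $(\partial_t+z\partial_x)g$ are bounded in $L^2(dtdx)$ uniformly in $z\in O$. Since $|\tau+z\xi|\ge c(|\tau|+|\xi|)$ for real $\tau$ and $\xi$, Plancherel's theorem bounds $g$ in $H^1$. Integrating this bound over $z\in O$ gives the first assertion. Finally, for almost every $(t,x)$, the left-hand side of \eqref{eq:CR} is holomorphic in $z$ and vanishes for almost every $z$.
\end{proof}

\subsection{Unique continuation}
A level set of $G$ is a graph over the region where $G$ is close to $-1/z$. Functions in $H^1$ need not be continuous, so this region need not be open. We therefore need unique continuation on the set where an $H^1$ cutoff is positive. The $\log\log$ estimate used below is familiar from the theory of quasiregular maps; compare \cite{MV}. We take representatives which are absolutely continuous in $x$ for almost every $t$.

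\begin{lemma}[Unique continuation with a rough cutoff]\label{lemma:UC}
Let $U\in H^1_\loc((0,1)\times\R;\C)$ be bounded. Let $\theta\in H^1((0,1)\times\R)$ be bounded, non-negative, and compactly supported. Suppose that
\[|\nabla U|^2\le C_0J_U\quad\text{almost everywhere on }\{\theta>0\},\quad\text{where }J_U=\Imr\left(\overline{\partial_tU}\,\partial_xU\right).\]
Then for almost every $t$, on each compact interval on which $\theta(t,\cdot)>0$, the function $U(t,\cdot)$ either has no zero or vanishes identically.
\end{lemma}

\begin{proof}
We may assume that $|U|\le\frac14$. For $0<\ve<\frac1{10}$, put
\[\Phi_\ve(w)=-\log\left(-\log\left(|w|^2+\ve\right)\right)\quad\text{for }|w|<\tfrac12.\]
The function $e^{-\Phi_\ve}$ is superharmonic, which means that $\Delta\Phi_\ve\ge|\nabla\Phi_\ve|^2$. Apply Stokes' theorem to $\theta^2U^*(*d\Phi_\ve)$, which is justified by approximating $U$ and $\theta$ in $H^1$ by uniformly bounded smooth functions. We get
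\[\int\theta^2|\nabla\Phi_\ve(U)|^2|\nabla U|^2\le C_0\int\theta^2(\Delta\Phi_\ve)(U)J_U\le2C_0\int\theta|\nabla\theta||\nabla\Phi_\ve(U)||\nabla U|.\]
By the Cauchy--Schwarz inequality,
\[\int\theta^2|\nabla(\Phi_\ve\circ U)|^2\le4C_0^2\int|\nabla\theta|^2.\]
By Fatou's lemma, for almost every $t$, the integrals $\int\theta^2|\partial_x(\Phi_\ve\circ U)|^2\,dx$ stay bounded along some sequence $\ve\to0$. So does the oscillation of $\Phi_\ve(U(t,\cdot))$ on a compact interval on which $\theta(t,\cdot)>0$. But $\Phi_\ve(0)\to-\infty$, whereas $\Phi_\ve(w)$ has a finite limit for $w\ne0$.
\end{proof}

\begin{prop}[The force determines the velocities]\label{prop:velocities}
Let $\eta_1$ and $\eta_2$ be minimizers with the same force $F$. Then their velocity distributions satisfy $\mu^1_{t,x}=\mu^2_{t,x}$ for almost every $(t,x)$.
\end{prop}

\begin{proof}
\textit{Step 1: Rescaling.} Let $O=\{|z-i|<\frac12\}$, with norm $\|\cdot\|$ on $\Bc(O)$, and let $H_0(z)=-1/z$. Fix an integer $L\ge1$. For the Cauchy transforms $G_j$ of the two minimizers, put
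\[H_j(t,x,z)=LG_j(t,x,Lz)=\int\frac{d\mu^j_{t,x}(v)}{v/L-z}\quad\text{for }z\in O.\]
Then $|H_j|\le2$. Write $m_1$ for the second moment of $\mu^1_{t,x}$. Since $1/(a-z)+1/z=a/(z(a-z))$,
\begin{equation}\label{eq:close}
\|H_1-H_0\|\le C\sqrt{m_1}/L.
\end{equation}
By Lemma \ref{lemma:CR}, $H_j$ is of class $H^1_\loc$ with values in $\Bc(O)$, and
\begin{equation}\label{eq:CRL}
\partial_tH_j+Lz\partial_xH_j+L^{-1}F\partial_zH_j=0.
\end{equation}

\textit{Step 2: Level curves of $H_1$.} By Rouch\'e's theorem and the implicit function theorem, there is an absolute constant $\delta>0$ with the following property. If $\|H-H_0\|<3\delta$ and $|c-i|<\delta$, then $H(\zeta)=c$ has exactly one solution $\zeta=\zeta_c(H)$ with $|\zeta-i|<\frac14$. Moreover, $|H'(\zeta)|\ge\frac12$, and $\zeta_c$ is a $C^1$ function of $H$ with bounded derivative.

Fix a smooth function $\beta\ge0$ equal to $1$ on $[0,\delta/2]$ and to $0$ on $[\delta,\infty)$. Fix a non-negative $\phi\in C_0^\infty((0,1)\times\R)$ equal to $1$ on $K\times[-1,2]$, where $K\subset(0,1)$ is compact. Put $\zeta=\zeta_c(H_1)$, and
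\[\theta=\phi\,\beta\left(\|H_1-H_0\|\right),\qquad U=\beta\left(\tfrac12\|H_1-H_0\|\right)\left(H_2(t,x,\zeta)-c\right),\]
with $U=0$ where the first factor vanishes. The function $U$ is the composition of $(H_1,H_2)$ with a $C^1$ function on $\Bc(O)^2$ whose derivative is bounded on bounded sets. So $U$ is bounded and of class $H^1_\loc$, and its derivatives are given by the chain rule. The same is true of $\theta$. Notice that $U=0$ for $x\notin[0,1]$.

\textit{Step 3: Elimination of the force.} Work on $\{\theta>0\}$, where $\|H_1-H_0\|<\delta$. Write $X=\partial_t+L\zeta\partial_x$. By the chain rule and \eqref{eq:CRL},
\[X\left[H_j(t,x,\zeta)\right]=\partial_zH_j(t,x,\zeta)\left(X\zeta-L^{-1}F\right)\quad\text{for }j=1,2.\]
For $j=1$, the left-hand side vanishes and $\partial_zH_1\ne0$. So $X\zeta=L^{-1}F$. For $j=2$, we then get $XU=0$. Consequently,
\[J_U=L(\Imr\zeta)|\partial_xU|^2\ge c_L|\nabla U|^2\quad\text{almost everywhere on }\{\theta>0\},\]
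with $c_L>0$. Thus, Lemma \ref{lemma:UC} applies.

\textit{Step 4: Continuation from the boundary.} Let $L$ run over the positive integers, and $c$ over a countably infinite subset of $\{|c-i|<\delta\}$. For almost every $t\in K$, the conclusion of Lemma \ref{lemma:UC} holds for all these pairs, and $m_1(t,\cdot)$ is bounded. Fix such a $t$. By \eqref{eq:close}, there is $L$ for which $\|H_1-H_0\|\le\delta/2$ for almost every $x$. Then $\theta(t,\cdot)=1$ on $[-1,2]$. Since $U(t,\cdot)$ vanishes on $[-1,0]$, it vanishes on $[-1,2]$.

Therefore, for almost every $x$, the functions $H_1(t,x,\cdot)$ and $H_2(t,x,\cdot)$ agree at the infinitely many points $\zeta_c(H_1)$ of the disk $\{|z-i|<\frac14\}$. So they coincide. A probability measure is determined by its Cauchy transform, and the proposition follows.
\end{proof}

\subsection{Tangent trajectories}
The force is not Lipschitz in general, so Newton's law does not imply that a trajectory is determined by its position and velocity. We deduce this from minimality. Here, as in Section \ref{sec:traj}, the pressure is extended to $\R$ by folding.

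Fix a minimizer $\eta$ and a compact interval $K\subset(0,1)$. Since $p\in L^2_\loc((0,1);C([0,1]))$, the excess is continuous in $\psi\in H^1$, provided that the supports stay in a compact subset of $(0,1)$. So Lemma \ref{lemma:excess} shows that, outside a single null set of paths,
\begin{equation}\label{eq:min}
\Ec(\gamma,\psi)\ge0\quad\text{for every compactly supported }\psi\in H^1(0,1).
\end{equation}
Fix $\chi\in C_0^\infty(0,1)$ with $\chi=1$ on $K$. For $n\ge1$, put $h_n=2^{-n}$ and
\[e_n(\gamma)=h_n^{-3}\int_{-2h_n}^{2h_n}\Ec(\gamma,a\chi)\,da.\]
By \eqref{eq:fold}, $\E[\Ec(\gamma,a\chi)+\Ec(\gamma,-a\chi)]=a^2\int\dot\chi^2\,dt$. So $\E e_n$ does not depend on $n$. Hence, $\sum n^{-3/2}e_n(\gamma)<\infty$ for almost every $\gamma$, and then
\begin{equation}\label{eq:en}
\sum_{n\le N}e_n(\gamma)=O(N^{3/2}).
\end{equation}
Call a path \emph{good} if it is $C^1$ on $(0,1)$ and satisfies \eqref{eq:min} and \eqref{eq:en}. Almost every path is good. While two good paths stay close, their relative motion is almost uniform.

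\begin{lemma}[Relative motion]\label{lemma:relative}
Let $\gamma_1,\gamma_2$ be good, and put $r=\gamma_2-\gamma_1$. Suppose that $|r|\le h_n$ on a compact interval $J\subset K$. Let $\ell$ be the affine function which agrees with $r$ at the endpoints of $J$. Then
\[\int_J|\dot r-\dot\ell|^2\,dt\le C\left(e_n(\gamma_1)+e_n(\gamma_2)\right)h_n^2,\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Write $h=h_n$.

\textit{Step 1: One path.} Let $\gamma$ be good. Let $S\in C^1(J\times\R)$ satisfy $|\partial_yS|\le\frac12$, and vanish for $t\in\partial J$ and for $|y|\ge2h$. For $|a|\le2h$, define $y_a(t)$ on $J$ by
\[y_a+S(t,y_a)=a,\]
and put $y_a=a\chi$ outside $J$. On $J$, we have $\dot y_a=-\partial_tS/(1+\partial_yS)$ and $da=(1+\partial_yS)\,dy$. So \eqref{eq:min} gives
\[0\le\int_{-2h}^{2h}\Ec(\gamma,y_a)\,da=h^3e_n(\gamma)+\int_J\int_\R\left(-\dot\gamma\,\partial_tS+\frac{(\partial_tS)^2}{2(1+\partial_yS)}-p(t,\gamma+y)\partial_yS\right)dydt.\]
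Therefore,
\begin{equation}\label{eq:one}
\int_J\int_\R\big(\dot\gamma\,\partial_tS+p(t,\gamma+y)\partial_yS\big)\,dydt\le h^3e_n(\gamma)+\int_J\int_\R(\partial_tS)^2\,dydt.
\end{equation}

\textit{Step 2: Two paths.} Put $\psi=r-\ell$, so that $|\psi|\le2h$. Fix $\phi\in C_0^\infty(-1,1)$ with integral $1$. For a small absolute constant $\kappa>0$, apply \eqref{eq:one} to $\gamma_1$ and $\gamma_2$ with
\[S_1=-\kappa\psi(t)\phi\left(\frac{y-r(t)}h\right)\quad\text{and}\quad S_2=\kappa\psi(t)\phi\left(\frac yh\right),\]
respectively. When we add the two inequalities, the pressure terms cancel. The rest of the left-hand side is $\kappa h\int_J\dot r\dot\psi\,dt=\kappa h\|\dot\psi\|_2^2$, with norms taken on $J$. So
\[\kappa h\|\dot\psi\|_2^2\le h^3\left(e_n(\gamma_1)+e_n(\gamma_2)\right)+C\kappa^2h\left(\|\dot\psi\|_2^2+h^{-2}\|\psi\dot r\|_2^2\right).\]
Since $|\dot\ell|\le2h/|J|$ and $\|\psi\|_2\le|J|\|\dot\psi\|_2$, we have
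\[\|\psi\dot r\|_2\le\|\psi\dot\psi\|_2+|\dot\ell|\|\psi\|_2\le4h\|\dot\psi\|_2.\]
For small $\kappa$, the last term is therefore absorbed by the left-hand side.
\end{proof}

\begin{prop}[Absence of tangencies]\label{prop:tangent}
If two good paths have the same position and velocity at some $t_0\in K$, then they coincide on $K$.
\end{prop}

\begin{proof}
Let $r=\gamma_2-\gamma_1$ be their difference, and put $e_n=e_n(\gamma_1)+e_n(\gamma_2)$. Suppose that $r$ is non-zero somewhere in $K$ to the right of $t_0$; the other side is treated in the same way. For large $n$, let $s_n>0$ be the least number with $|r(t_0+s_n)|=h_n$. The sequence $s_n$ is decreasing.

Apply Lemma \ref{lemma:relative} on $J=[t_0,t_0+s_n]$. At time $t_0+s_{n+1}$, we have $|r|=h_n/2$ and $|\ell|=h_ns_{n+1}/s_n$. At time $t_0+s_n$, we have $r=\ell$. The Cauchy--Schwarz inequality between these two times gives
\begin{equation}\label{eq:ratio}
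\left|\frac{2s_{n+1}}{s_n}-1\right|\le C\sqrt{e_n(s_n-s_{n+1})}.
\end{equation}
By \eqref{eq:en} and the Cauchy--Schwarz inequality, the sum of the right-hand sides over $n\le N$ is $O(N^{3/4})$. Multiplying the ratios, we obtain
\[s_N\le C2^{-N}\exp\left(CN^{3/4}\right).\]
Since $e_n=O(n^{3/2})$, the right-hand side of \eqref{eq:ratio} is then summable. Multiplying the ratios again shows that $s_N\le Ch_N$. So $s_N\to0$ and $|r(t_0+s_N)|/s_N\ge1/C$. This contradicts $r(t_0)=\dot r(t_0)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unique}}
Let $\eta_1$ and $\eta_2$ be minimizers for the same coupling. Then $\eta=\frac12(\eta_1+\eta_2)$ is also a minimizer. Exhaust $(0,1)$ by countably many intervals $K$. By Proposition \ref{prop:tangent}, there is a Borel set $\Gamma$ with $\eta(\Gamma)=1$ on which
\[\pi_t(\gamma)=(\gamma(t),\dot\gamma(t))\]
is injective for every $t\in(0,1)$. Both $\eta_1$ and $\eta_2$ are carried by $\Gamma$. They have the same force, so Proposition \ref{prop:velocities} gives $(\pi_t)_*\eta_1=(\pi_t)_*\eta_2$ for almost every $t$. Fix such a $t$. For a Borel set $B\subset\Gamma$, the image $\pi_t(B)$ is Borel by the Lusin--Souslin theorem, and
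\[\eta_1(B)=(\pi_t)_*\eta_1\left(\pi_t(B)\right)=(\pi_t)_*\eta_2\left(\pi_t(B)\right)=\eta_2(B).\]
Thus, $\eta_1=\eta_2$, and Theorem \ref{thm:unique} is proved.

\begin{rmk}[The role of the boundary]
The two rigid motions of the circle in Section \ref{sec:intro} have $F=0$ and $G=1/(\pm\frac12-z)$. Both functions solve \eqref{eq:CR}, but they agree nowhere. On the interval, the fluid at rest provides a region in which all Cauchy transforms agree. So the boundary plays the part which ergodicity plays in \cite{H}.
\end{rmk}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Pressures which are not semiconcave}\label{sec:rough}
This appendix proves Theorem \ref{thm:rough}. Flows on other bounded intervals are defined by an affine change of variable, and pressures are normalized by \eqref{eq:pm}.

\begin{rmk}[Outline of the construction]
We add a ripple of wavelength about $1/k$ and height about $k^{-3/2}$ to a harmonic potential, away from its minimum. The second derivative of the ripple is of size $k^{1/2}$. But its integral along a trajectory is small, because the particles accelerate through the ripple. So the trajectories remain minimizing. We then approximate the endpoint laws by maps, and place rescaled copies side by side.
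\end{rmk}

\subsection{Stationary minimizers}
Fix a non-zero function $\beta\in C_0^\infty(\frac14,\frac12)$ with $\beta\ge0$. For small $\delta>0$ and $k\ge1$, put
\[P_k(x)=\frac{x^2}2+q(x),\quad\text{where }q(x)=\delta k^{-3/2}\beta(x)\cos kx.\]

\begin{lemma}[Rippled potentials]\label{lemma:ripple}
There is $\delta>0$ such that, for every $k\ge1$, the function $P_k-\frac12$ is the pressure of a minimizer on $[-1,1]$.
\end{lemma}

\begin{proof}
Take $\delta$ so small that $|q'|\le\frac18$ and $P_k<\frac12$ on $(-1,1)$. Consider the arcsine law
\[d\mu_x(v)=\frac{dv}{\pi\sqrt{1-2P_k(x)-v^2}}\quad\text{on }\left\{v^2<1-2P_k(x)\right\}.\]
For $q=0$, this is Brenier's example \cite{B89}; see also \cite{BFS}. The density is a function of the energy $\frac12v^2+P_k(x)$. So the probability measure $\frac12\,dx\,d\mu_x(v)$ is invariant under $\ddot\gamma=-P_k'(\gamma)$, and its trajectories form an incompressible flow with $m=\frac12-P_k$. The mean of $\int_0^1P_k(\gamma)\,dt$ is the same for all incompressible flows. So it suffices to show that every solution $\gamma:[0,1]\to\R$ minimizes
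\[A(\gamma)-\int_0^1P_k(\gamma)\,dt\]
among the paths with its endpoints.

The motion is harmonic for $x\le\frac14$, so an excursion into $\{x<0\}$ lasts for time $\pi>1$. Hence, $\{\gamma>0\}$ is an interval, and $\gamma$ is concave on it. It follows that $\{\gamma\ge\frac14\}$ is an interval, on which $\ddot\gamma\le-\frac18$ and $\beta\circ\gamma$ has total variation at most $2\|\beta'\|_1$. The van der Corput lemma for phases with second derivative bounded away from zero \cite[Chapter VIII, Section 1.2]{St} gives
\[\left|\int_0^t\beta(\gamma)e^{ik\gamma}\,ds\right|\le Ck^{-1/2}.\]
So $W(t)=\int_0^tq''(\gamma)\,ds$ satisfies $|W|\le C\delta$, uniformly in $k$ and $\gamma$. For non-zero $\psi\in H_0^1(0,1)$ and small $\delta$,
\[\int_0^1P_k''(\gamma)\psi^2\,dt=\int_0^1\left(\psi^2-2W\psi\dot\psi\right)dt\le\left(\pi^{-2}+C\delta\right)\int_0^1\dot\psi^2\,dt<\int_0^1\dot\psi^2\,dt.\]
Thus, a non-zero Jacobi field along $\gamma$ cannot vanish at both $0$ and $1$. So for fixed $\gamma(0)$, the endpoint $\gamma(1)$ is a strictly monotone function of $\dot\gamma(0)$, and each pair of endpoints is joined by at most one solution. The functional is coercive, since $q$ is bounded and $\pi^2>1$. So its minimum is attained, necessarily at this solution.
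\end{proof}

For $h=\pi/k$, the second difference of $P_k$ is
\[h^2-\delta k^{-3/2}\big(\beta(x+h)+\beta(x-h)+2\beta(x)\big)\cos kx.\]
Hence, there is $c>0$ such that, for large $k$ and every $K$,
\begin{equation}\label{eq:lower}
N_{P_k}\left(K,(-1,1),h\right)\ge c|K|h^{3/2}.
\end{equation}

\subsection{Approximation and gluing}
The pressure is known to depend continuously on the coupling; see Baradat \cite{Ba}. We prove the special case which we need.

\begin{lemma}[Approximation by maps]\label{lemma:maps}
For every coupling $\nu$ on $[0,1]$, there are interval exchange maps $T_N$ whose pressures converge to that of $\nu$ weakly as measures on $[0,1]^2$.
\end{lemma}

\begin{proof}
Divide $[0,1]$ into $N$ equal cells $C_i$. Cut $C_i$ into intervals of lengths $\nu(C_i\times C_j)$, and translate the $j$-th one into $C_j$ so that the images tile $C_j$. This defines $T_N$. Its coupling $\nu_N$ gives each $C_i\times C_j$ the same mass as $\nu$ does.

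We may therefore realize $(X_0',X_1')$ with law $\nu_N$ and $(X_0,X_1)$ with law $\nu$ so that $X_j$ and $X_j'$ lie in the same cell. Rescaling the uniform bound on the least action, we can join $X_j$ and $X_j'$ by an incompressible flow of action $O(N^{-2})$. Use these two flows on the first and the last time intervals of length $1/N$, and the minimizer $\eta$ for $\nu$ in between. This shows that the minimizer $\eta_N$ for $\nu_N$ satisfies
\[A(\eta_N)\le A(\eta)+O(1/N).\]
The sublevel sets of $A$ are compact in the uniform topology. By Theorem \ref{thm:unique}, it follows that $\eta_N\to\eta$ weakly and $A(\eta_N)\to A(\eta)$.

Let $\phi(t,x)$ be continuous with $|\phi|\le\frac12$. The two functionals $\int_0^1(1\pm\phi(t,\gamma))\dot\gamma^2\,dt$ are lower semicontinuous, and their sum is $4A$. So the mean of each of them under $\eta_N$ converges to its mean under $\eta$. By \eqref{eq:pm}, this is the convergence of the pressures.
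\end{proof}

\begin{lemma}[Gluing]\label{lemma:glue}
Partition $[0,1]$ into countably many intervals, up to a null set. Choose a minimizer on each of them. Then their mixture, weighted by the lengths of the intervals, is a minimizer.
\end{lemma}

\begin{proof}
Let $\xi$ be a competitor of finite action, and let $I=(b,b')$ be one of the intervals. Restrict $\xi$ to the paths which start, and hence end, in $I$. Let $\rho$, $j$, and $e$ be the moments of orders $0$, $1$, and $2$ in the velocity of this restriction, as densities in $(t,x)$. Then $\rho\le1$ and $j^2\le\rho e$. Put
\[\Psi(t,x)=b+\int_0^x\rho(t,y)\,dy.\]
This function is continuous, with $\partial_x\Psi=\rho\in L^\infty$ and $\partial_t\Psi=-j\in L^2$. The paths $\Psi(t,\gamma(t))$ are distributed according to the Lebesgue measure on $I$ at every time, and they have the same endpoints as $\gamma$. Their velocity is $\rho\dot\gamma-j$. Indeed, the chain rule follows by mollifying $\Psi$, since the law of $(t,\gamma(t))$ has a bounded density. So their total action is
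\[\frac12\iint\left(\rho^2e-\rho j^2\right)dxdt\le\frac12\iint e\,dxdt.\]
Thus, the action of the restriction is at least $|I|$ times that of the chosen minimizer on $I$. Now sum over the intervals.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rough}}
Leave the fluid at rest on $[0,\frac12]$. For $n\ge1$, put
\[I_n=\left(\tfrac12+2^{-n-1},\tfrac12+2^{-n}\right).\]
On $I_n$, place a rescaled copy of the minimizer of Lemma \ref{lemma:ripple} with $k=k_n$, and denote its pressure by $p_n$. By \eqref{eq:lower},
\[N_{p_n}(K,I_n,\ve_n)\ge c_n|K|\ve_n^{3/2},\quad\text{where }\ve_n=\frac{\pi|I_n|}{2k_n},\]
and $c_n>0$ does not depend on $k_n$. Choose $k_n$ so large that $c_n\ge2\ve_n^{1/n}$. By Lemma \ref{lemma:glue} and \eqref{eq:pm}, the glued flow is a minimizer whose pressure equals $p_n$ on $I_n$. Since every open interval containing $\frac12$ contains $I_n$ for large $n$, this is the required example with time-independent pressure.

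To obtain a map, enumerate the open intervals in $(0,1)$ with rational endpoints as $K_1,K_2,\dots$. The quantity $N_p(K,I,h)$ is a supremum of integrals of $p$ against continuous functions, so it is lower semicontinuous under weak convergence. By Lemma \ref{lemma:maps}, there is an interval exchange map of $I_n$ whose pressure $\tilde p_n$ satisfies
\[N_{\tilde p_n}(K_j,I_n,\ve_n)\ge|K_j|\ve_n^{3/2+1/n}\quad\text{for }j\le n.\]
Let $T$ be this map on each $I_n$, and the identity on $[0,\frac12]$. By Lemma \ref{lemma:glue}, its pressure $p$ equals $\tilde p_n$ on $I_n$. So $\ve_n^{-s}N_p(K,I,\ve_n)\to\infty$ for all $s$, $K$, and $I$ as in the theorem.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
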